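\documentclass[11pt,leqno]{amsart}

\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem*{problem*}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\hill}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\soc}{\operatorname{soc}}
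\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\begin{document}

\title[The uniformly bounded dual of $\GL(n)$]{The uniformly bounded dual of $\GL(n)$ consists of the balanced products of Speh representations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 22E46, 22E50; Secondary 22D12, 11F70}

\maketitle

\begin{abstract}
We classify the irreducible admissible representations of $\GL(n,F)$ which can be realized as uniformly bounded representations on a Hilbert space, for every $n$ and every local field $F$ of characteristic zero. They are the products of Speh representations twisted by real exponents of absolute value less than $1/2$, subject to one linear equation for each length of Speh representation that occurs. The classification for $\SL(n,F)$ follows. The representations are constructed by analytic continuation, using Rankin--Selberg gamma factors. The proof that there are no others rests on an extension of Kirillov's conjecture to uniformly bounded representations.
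\end{abstract}

\section{Introduction}

Let $G$ be a reductive group over a local field and $K$ a maximal compact subgroup. A strongly continuous representation $\pi$ of $G$ on a Hilbert space is uniformly bounded if $\sup_{g}\norm{\pi(g)}<\infty$. An irreducible admissible representation is called uniformly bounded if it has the same module of $K$-finite vectors as such a $\pi$. The equivalence classes of these representations form the \emph{uniformly bounded dual} of $G$. It contains the unitary dual.

In rank one this set is well understood. Kunze and Stein \cite{KS60} continued the principal series of $\SL(2,\R)$ to a strip of uniformly bounded representations, Sally \cite{Sal68} treated other local fields, and Cowling treated the simple Lie groups of real rank one (\cite{Cow83}, see also \cite{ACD04}). As Nishikawa deduces in \cite[Section 2]{Nis20}, a non-trivial irreducible admissible representation of $\SO_0(n,1)$, $\SU(n,1)$ or $\Sp(n,1)$ is uniformly bounded exactly when its $K$-finite matrix coefficients vanish at infinity. For $\Sp(n,1)$, the non-unitary members of the uniformly bounded dual are the source of the proper $1$-cocycles of \cite{Nis20}, and Julg's approach to the Baum--Connes conjecture \cite{Jul19} depends on them.

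Much less is known in higher rank. Kunze and Stein \cite{KS61} continued the principal series of $\SL(n,\bC)$ to a tube around the unitary axis, and Stein \cite{Ste67} studied the continuation of a degenerate series. In the other direction, Lafforgue's strong property (T) \cite{Laf08} shows that decay of matrix coefficients is not a sufficient condition for $\SL(3)$. To our knowledge, the following problem has not been solved for any simple group of rank at least two.

\begin{problem*} Determine the uniformly bounded dual of $G$. \end{problem*}

We solve it for $\GL(n,F)$ and $\SL(n,F)$, where $F$ is $\R$, $\bC$ or a finite extension of $\mathbb{Q}_p$. Let $\nu=|\det|_F$, and let $\times$ denote normalized parabolic induction. By a \emph{discrete series} we mean an irreducible unitary representation $\delta$ of some $\GL(d,F)$ which is square-integrable modulo the center, and we write $d=d(\delta)$. The \emph{Speh representation} $u(\delta,m)$ is the Langlands quotient of
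\[
\delta\nu^{(m-1)/2}\times\delta\nu^{(m-3)/2}\times\cdots\times\delta\nu^{-(m-1)/2}.
\]
For example, $u(\delta,1)=\delta$, and $u(\chi,m)=\chi\circ\det$ if $\chi$ is a unitary character of $F^\times$. We call a product
\begin{equation}\label{eq-product}
u(\delta_1,m_1)\nu^{s_1}\times\cdots\times u(\delta_k,m_k)\nu^{s_k},\qquad s_j\in\R,
\end{equation}
\emph{balanced} if
\begin{equation}\label{eq-balanced}
|s_j|<\tfrac12\ \text{ for every $j$},\qquad \sum_{j\,:\,m_j=m}d(\delta_j)\,s_j=0\ \text{ for every $m\geq1$}.
\end{equation}

\begin{introtheorem}\label{introthm-main} (Theorem \ref{thm-main}) Every balanced product is irreducible and uniformly bounded. Every irreducible admissible uniformly bounded representation of $\GL(n,F)$ is a balanced product, whose factors are unique up to order.
\end{introtheorem}

By the classification of Tadi\'c and Vogan, a balanced product is unitarizable exactly when its factors with $s_j\neq0$ come in pairs $u(\delta,m)\nu^{\pm s}$. So one passes from the unitary dual to the uniformly bounded dual by replacing this symmetry by the linear equations in \eqref{eq-balanced}. In particular, an irreducible principal series $\chi_1\nu^{s_1}\times\cdots\times\chi_n\nu^{s_n}$, with $\chi_j$ unitary, is uniformly bounded if and only if
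\[
\max_j|s_j|<\tfrac12\quad\text{and}\quad s_1+\cdots+s_n=0.
\]
This is the exact domain for the continuation problem of Kunze and Stein. It also follows that every irreducible admissible uniformly bounded representation of $\GL(n,F)$ which is Hermitian, or which has the infinitesimal character of the trivial representation, is similar to a unitary one (Corollary \ref{cor-unitary}). Both statements fail for $\Sp(n,1)$.

In Section \ref{sec-construction}, after preliminaries in Section \ref{sec-prelim}, we construct the representations. As in \cite{KS61}, we realize a whole family on one Hilbert space by means of the mirabolic subgroup $P_n$, which consists of the matrices with last row $(0,\dots,0,1)$. When all $m_j=1$, the group $P_n$ acts independently of the parameter, and the action of its transpose varies through conjugation by a Rankin--Selberg gamma factor. The equation in \eqref{eq-balanced} makes the powers of the conductor in this factor cancel. When all $m_j=m\geq2$, no further estimate is needed: $P_n$ acts through the family for $m-1$, and Schur's lemma forces a copy of $\SL(m,F)$ to act independently of the parameter.

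In Section \ref{sec-Kirillov}, we prove the following result, on which the converse depends.

\begin{introtheorem}\label{introthm-Kirillov} (Proposition \ref{prop-unique}, Theorem \ref{thm-Kirillov}, Corollary \ref{cor-products}) Let $\pi$ be an irreducible admissible uniformly bounded representation of $\GL(n,F)$ on a Hilbert space. Then $\pi$ is determined up to similarity by its module of $K$-finite vectors, and its restriction to $P_n$ is topologically irreducible. Any product of such representations is irreducible.
\end{introtheorem}

For unitary $\pi$, irreducibility on $P_n$ is Kirillov's conjecture, proved by Bernstein \cite{Ber84} and Baruch \cite{Bar03}. Their argument still shows that the commutant of $\pi(P_n)$ is trivial. This no longer implies irreducibility, because invariant subspaces need not have invariant complements. We overcome this by describing a canonical $P_n$-invariant subspace in terms of $\GL(n-1,F)$ alone. It is then invariant under the transpose of $P_n$ as well.

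In Section \ref{sec-classification}, we deduce Theorem \ref{introthm-main} by adapting the factorization argument of Tadi\'c \cite{Tad86}. The unitary classification is an input throughout. We make no claim about non-admissible irreducible representations.

\section{Preliminaries on the mirabolic subgroup}\label{sec-prelim}

\subsection*{Notation}
We write $G_n=\GL(n,F)$, with $G_0$ the trivial group. Let $N_n$ be the group of upper unitriangular matrices, and let $\iota(g)={}^tg^{-1}$. We fix the standard additive character $\psi$ of $F$, which has conductor zero if $F$ is non-archimedean. It defines a generic character of $N_n$, also written $\psi$. Let $\fz_n$ be the center of the enveloping algebra of $G_n$ if $F$ is archimedean, and the Bernstein center otherwise. In both cases its characters are called infinitesimal characters.

For a second countable locally compact group $H$, let $\cU(H)$ be the category of strongly continuous uniformly bounded representations on separable Hilbert spaces, with bounded intertwiners. Isomorphism in this category is similarity, denoted by $\cong$. Subrepresentations are closed, and irreducibility is topological. We write $1$ for the one-dimensional representation of a trivial group.

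A \emph{module} is a $(\mathfrak g,K)$-module if $F$ is archimedean, and a smooth representation otherwise. For $\pi\in\cU(G_n)$, let $V(\pi)$ be its module of $K$-finite smooth vectors. We say that $\pi$ has \emph{finite length} if $V(\pi)$ is admissible and of finite length. In that case the subrepresentations of $\pi$ correspond bijectively to the submodules of $V(\pi)$. We refer to \cite{Wal} and \cite{BZ77} for such standard facts.

\subsection*{The unitary dual}
Let $\cR$ be the direct sum over $n$ of the Grothendieck groups of admissible modules of finite length for $G_n$. It is a commutative ring under $\times$. The Langlands classification writes each irreducible module as $L(a)$, for a unique finite formal sum $a$ of symbols $[\delta\nu^x]$ with $\delta$ a discrete series and $x\in\R$.

\begin{theorem}\label{thm-Tadic} (\cite{Tad86}, \cite{Vog86}, \cite{Tad09})
\begin{enumerate}
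\item $\cR$ is a polynomial ring over $\Z$, and every $u(\delta,m)\nu^s$ is a prime element of it.
\item $L(a+b)$ is a constituent of $L(a)\times L(b)$.
\item All products of the modules $u(\delta,m)$ and $u(\delta,m)\nu^{\alpha}\times u(\delta,m)\nu^{-\alpha}$, $0<\alpha<1/2$, are irreducible and unitarizable. They exhaust the unitary dual.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-BB} (\cite{Ber84}, \cite{Bar03}) Let $\Theta$ be a distribution on $G_n$ which is invariant under conjugation by $P_n$. If $F$ is archimedean, suppose also that it is an eigendistribution for $\fz_n$. Then $\Theta$ is invariant under conjugation by $G_n$.
\end{theorem}

\subsection*{Induced representations}
Let $H$ be a closed subgroup of $G$ and $\rho\in\cU(H)$. After choosing a Borel section of $G\to G/H$, the usual formula for unitary induction defines a representation $\Ind_H^G\rho$ on $L^2(G/H;\hill_\rho)$, with the same bound as $\rho$. Induction in stages, the formula for restriction to a subgroup with a conull orbit in $G/H$, and the identity $\Ind(\rho\otimes\rho'|_H)\cong(\Ind\rho)\otimes\rho'$ all hold up to similarity. Indeed, in each case the usual isomorphism is a unitary change of variables combined with pointwise multiplication by operators of the given representations, and these are uniformly bounded. The isomorphisms are \emph{natural}: they commute with intertwiners and respect subrepresentations. In particular $\pi_1\times\pi_2$ is defined for $\pi_i\in\cU(G_{n_i})$. If both factors have finite length, its module is $V(\pi_1)\times V(\pi_2)$.

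Mackey's imprimitivity theorem extends to this setting.

\begin{lemma}\label{lem-imprimitivity} Let $\pi\in\cU(G)$, and let $\mathsf{E}$ be a projection-valued measure on $G/H$ with $\pi(g)\mathsf{E}(B)\pi(g)^{-1}=\mathsf{E}(gB)$. Then $\pi\cong\Ind_H^G\rho$ for some $\rho\in\cU(H)$, with $\mathsf{E}$ corresponding to the multiplication operators. The intertwiners between induced representations which commute with the multiplication operators are those induced from $H$. The same holds for the subrepresentations which are stable under these operators.
\end{lemma}
\begin{proof}
Similar projection-valued measures are unitarily equivalent. Hence $\mathsf E$ has a quasi-invariant measure class and constant multiplicity, and we may take $\hill_\pi=L^2(G/H;\hill_0)$. Then
\[
(\pi(g)f)(x)=r(g,x)^{1/2}c(g,x)f(g^{-1}x),
\]
where $r$ is the Radon--Nikodym derivative and $c$ is a measurable cocycle with $c$ and $c^{-1}$ bounded. Put $C(g_1,g_2)=c(g_1g_2^{-1},g_1H)$. We have $C(g_1,g_2)C(g_2,g_3)=C(g_1,g_3)$ almost everywhere. By Fubini's theorem, $C(g_1,g_2)=b(g_1)b(g_2)^{-1}$ almost everywhere, with $b$ and $b^{-1}$ bounded. Since $C(g_1h,g_2h)=C(g_1,g_2)$ for $h\in H$, the function $g\mapsto b(g)^{-1}b(gh)$ is almost everywhere equal to a constant $\rho(h)$. Then $\rho$ is a bounded measurable homomorphism, so it is strongly continuous. Multiplication by $b^{-1}$ identifies $\pi$ with $\Ind\rho$, viewed as a space of equivariant functions on $G$.

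An intertwiner or a subspace as in the statement is a measurable field over $G/H$. Its lift to $G$ is invariant under left translations, so it is almost everywhere constant, and the constant value is compatible with the action of $H$.
\end{proof}

\begin{lemma}\label{lem-Fourier} Let a group $B$ act linearly on a finite-dimensional $F$-vector space $X$, preserving a subspace $X_0$ and a covector $\eta$ on $X_0$. Suppose that the orbit of $\xi$ is conull in the affine space of extensions of $\eta$ to $X$, and let $B_\xi$ be its stabilizer. Then, naturally in $\rho\in\cU(B)$,
\[
\Ind_{B\ltimes X_0}^{B\ltimes X}(\rho\otimes\psi\circ\eta)\cong\Ind_{B_\xi\ltimes X}^{B\ltimes X}(\rho|_{B_\xi}\otimes\psi\circ\xi).
\]
\end{lemma}
\begin{proof} By the tensor identity we may take $\rho$ trivial. The isomorphism is then the Fourier transform along $X/X_0$. \end{proof}

\subsection*{Adduced representations}
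We have $P_n=G_{n-1}\ltimes F^{n-1}$. For $\sigma\in\cU(G_{n-1})$, let $E\sigma\in\cU(P_n)$ be its extension with $F^{n-1}$ acting trivially. For $\rho\in\cU(P_{n-1})$, let
\[
I\rho=\Ind_{P_{n-1}\ltimes F^{n-1}}^{P_n}\big(\rho\otimes\psi(x_{n-1})\big).
\]
By induction in stages, $I^{k-1}E\sigma$ is induced from $G_{n-k}N_n$, for $\sigma\in\cU(G_{n-k})$. Here the unipotent radical of $G_{n-k}N_n$ acts by a character which is generic on the lower block $N_k$ and trivial on the upper right $(n-k)\times k$ block.

\begin{proposition}\label{prop-Mackey} Every $\rho\in\cU(P_n)$ is similar to $\bigoplus_{k=1}^nI^{k-1}E\sigma_k$ with $\sigma_k\in\cU(G_{n-k})$. Intertwiners and subrepresentations correspond bijectively to tuples of intertwiners and of subrepresentations of the $\sigma_k$.
\end{proposition}
\begin{proof}
The group $F^{n-1}$ is amenable, so it acts unitarily after a change to an equivalent inner product. Its spectral measure is covariant under $P_n$, commutes with intertwiners, and preserves subrepresentations. There are two orbits on the dual of $F^{n-1}$: the origin, and its complement $P_n/(P_{n-1}\ltimes F^{n-1})$. Lemma \ref{lem-imprimitivity} gives $\rho\cong E\sigma_1\oplus I\rho'$, with the corresponding description of intertwiners and subrepresentations. Now use induction on $n$.
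\end{proof}

If $\pi\in\cU(G_n)$ and $\pi|_{P_n}\cong I^{d-1}E\sigma$, we say that $\pi$ has \emph{depth} $d$ and \emph{adduced representation} $A\pi=\sigma$. This terminology comes from the unitary case \cite{Sah89}. The operation $A$ commutes with twists by unitary characters. We use the following known fact (\cite{Ber84}, \cite{Tad87} for non-archimedean $F$; \cite{Sah89}, \cite{SS90} for archimedean $F$):
\begin{equation}\label{eq-Speh}
\text{the unitary representation $u(\delta,m)$ has depth $d(\delta)$, and $Au(\delta,m)=u(\delta,m-1)$.}
\end{equation}
Here $u(\delta,0)=1$.

\subsection*{Products}
The next result is due to Sahi \cite{Sah89} for unitary representations. We follow his argument. Let $n=a+b$, and let $V_0\subset F^n$ be the kernel of the last coordinate, so that $P_n=\GL(V_0)\ltimes V_0$. The stabilizer in $P_n$ of an $a$-dimensional subspace $W\not\subset V_0$ acts on $W$ through $P_a$ and on $F^n/W$ through $G_b$. For $\rho\in\cU(P_a)$ and $\pi\in\cU(G_b)$, let $\rho\rtimes\pi\in\cU(P_n)$ be induced from $\rho\otimes\pi$. Such subspaces $W$ form a conull orbit in the Grassmannian, so
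\[
(\pi_1\times\pi_2)|_{P_n}\cong(\pi_1|_{P_a})\rtimes\pi_2 .
\]

\begin{proposition}\label{prop-Sahi} Let $\pi\in\cU(G_b)$ have depth $l$. Then, naturally in $\sigma\in\cU(G_{a-k})$,
\[
(I^{k-1}E\sigma)\rtimes\pi\cong I^{k+l-1}E(\sigma\times A\pi).
\]
In particular, if $\pi_i$ has depth $d_i$, then $\pi_1\times\pi_2$ has depth $d_1+d_2$ and $A(\pi_1\times\pi_2)\cong A\pi_1\times A\pi_2$.
\end{proposition}
\begin{proof}
The stabilizer in $P_n$ of a subspace of $V_0$ acts on this subspace through a general linear group and on the quotient of $F^n$ through a mirabolic group. Let $\sigma\ltimes\rho$ denote the representation induced from $\sigma\otimes\rho$ in this situation. Induction in stages gives
\begin{equation}\label{eq-closed}
\sigma\ltimes I\rho\cong I(\sigma\ltimes\rho),\qquad \sigma\ltimes E\sigma'\cong E(\sigma\times\sigma').
\end{equation}
We also have
\begin{equation}\label{eq-open}
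I\rho\rtimes\pi\cong I(\rho\rtimes\pi),\qquad E\sigma\rtimes\pi\cong I(\sigma\ltimes\pi|_{P_b}).
\end{equation}
To see this, put $W_0=W\cap V_0$. The stabilizer of $W$ is $Q\ltimes W_0$, where $Q\subset\GL(V_0)$ is the stabilizer of $W_0$. Each left side of \eqref{eq-open} is induced from $Q_\eta\ltimes W_0$, with $W_0$ acting by $\psi\circ\eta$. The covector $\eta$ is non-zero in the first case and zero in the second. In both cases $Q_\eta$ is transitive on the non-zero extensions $\xi$ of $\eta$ to $V_0$. By Lemma \ref{lem-Fourier}, the representation is induced from $Q_\xi\ltimes V_0$. So it is $I$ applied to a representation of the mirabolic group of $(V_0,\xi)$, induced from the stabilizer of $W_0$. Since $W_0\not\subset\ker\xi$ in the first case and $W_0\subset\ker\xi$ in the second, we obtain \eqref{eq-open}.

Now \eqref{eq-open} gives $(I^{k-1}E\sigma)\rtimes\pi\cong I^k(\sigma\ltimes I^{l-1}EA\pi)$, and \eqref{eq-closed} finishes the proof.
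\end{proof}

An irreducible tempered representation $\tau$ of $G_b$ is a product of discrete series. Hence it has depth $b$ and $A\tau=1$.

\begin{corollary}\label{cor-lattice} Let $\sigma\in\cU(G_a)$, and let $\tau$ be an irreducible tempered representation of $G_b$. Every subrepresentation of $\sigma\times\tau$ equals $\sigma_0\times\tau$ for a subrepresentation $\sigma_0$ of $\sigma$.
\end{corollary}
\begin{proof}
Write $\sigma|_{P_a}\cong\bigoplus_kI^{k-1}E\sigma_k$. Then $(\sigma\times\tau)|_{P_n}\cong\bigoplus_kI^{k+b-1}E\sigma_k$, naturally in the $\sigma_k$. Apply Proposition \ref{prop-Mackey} to both $P_a$ and $P_n$. It shows that every closed $P_n$-invariant subspace is $\rho\rtimes\tau$ for a subrepresentation $\rho$ of $\sigma|_{P_a}$. Such a subspace is stable under multiplication by bounded functions on the Grassmannian. If it is $G_n$-invariant, then by Lemma \ref{lem-imprimitivity} it is induced from a subrepresentation of $\sigma\otimes\tau$. The latter has the form $\sigma_0\otimes\tau$, because $\tau$ is unitary and irreducible.
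\end{proof}

\section{Balanced products are uniformly bounded}\label{sec-construction}

Fix discrete series $\delta_1,\dots,\delta_k$ and real numbers $s_j$ with $|s_j|<1/2$. Put $d_j=d(\delta_j)$ and $d=\sum d_j$, and assume that $\sum d_js_j=0$. We study the modules
\[
\pi_z^m=u(\delta_1,m)\nu^{zs_1}\times\cdots\times u(\delta_k,m)\nu^{zs_k}
\]
of $G_{dm}$, for $z$ in the strip $\Sigma=\{z: |s_j\re z|<1/2\text{ for all }j\}$. This strip contains $z=1$. For imaginary $z$, the module $\pi_z^m$ is irreducible and unitarizable, and we use the same symbol for its unitary completion.

By a \emph{holomorphic family} for a group $H$ we mean representations $R_z\in\cU(H)$, $z\in\Sigma$, on one Hilbert space, such that each $z\mapsto R_z(h)$ is holomorphic and $\sup_h\norm{R_z(h)}$ is locally bounded in $z$.

\begin{lemma}\label{lem-continuation} Let $H_1,H_2$ be closed subgroups of $G$, and suppose that every element of $G$ is a product of a bounded number of elements of $H_1\cup H_2$. Suppose we are given holomorphic families for $H_1$ and $H_2$ on the same Hilbert space, which for each imaginary $z$ are the restrictions of a unitary representation of $G$. Then they are the restrictions of a holomorphic family for $G$.
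\end{lemma}
\begin{proof}
Define $R_z(g)$ by writing $g$ as a product of elements of $H_1\cup H_2$. By the identity theorem, the result does not depend on the product chosen. So $R_z$ is a homomorphism, holomorphic in $z$, with locally bounded $\sup_g\norm{R_z(g)}$. If $g_i\to g$, the matrix coefficients of $R_z(g_i)$ converge to those of $R_z(g)$ for imaginary $z$, and hence for all $z$ by Vitali's theorem. Thus $R_z$ is weakly continuous, and therefore strongly continuous.
\end{proof}

\subsection*{Gamma factors}
We recall what we need from Rankin--Selberg theory (\cite{JPSS83}, \cite{Jac09}) and from the Whittaker--Plancherel theorem (see \cite[Section 2]{BP21} for an account covering all $F$). The representation $\cK_r=L^2(N_r\backslash G_r,\psi)$ is a multiplicity-free direct integral
\begin{equation}\label{eq-Plancherel}
\cK_r\cong\int^\oplus\tau\,d\mu(\tau)
\end{equation}
of irreducible tempered representations. Let $\pi$ be an irreducible tempered representation of $G_n$. Restriction to $G_{n-1}$ maps its $\psi$-Whittaker model onto a dense subspace of $\cK_{n-1}$. The resulting inner product is $G_n$-invariant, and $P_n$ acts by $I^{n-1}E1$. The $\tau$-component of the restriction of a Whittaker function $W$ is given by the absolutely convergent integrals
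\[
\Psi(W,W')=\int_{N_{n-1}\backslash G_{n-1}}W\begin{pmatrix}g&\\&1\end{pmatrix}W'(g)\,dg,
\]
where $W'$ runs over the $\psi^{-1}$-Whittaker model of $\tau^\vee$. Put $\widetilde W(g)=W(w\iota(g))$, where $w$ is the longest permutation matrix of the relevant size. The functional equation at $s=1/2$ is
\begin{equation}\label{eq-FE}
\Psi(\widetilde W,\widetilde W')=\omega_\tau(-1)^{n-1}\gamma(\tfrac12,\pi\times\tau^\vee)\,\Psi(W,W'),
\end{equation}
where $\omega_\tau$ is the central character. The gamma factor is that of the tensor product of the Langlands parameters (\cite{Jac09}, \cite{HT01}). In particular it is multiplicative in $\pi$.

\begin{lemma}\label{lem-gamma} Let $r\geq1$. There is a positive function $C$ on the irreducible tempered representations of $G_r$ with the following property. For each discrete series $\delta$, the function $\gamma(\frac12+\lambda,\delta\times\tau)$ is holomorphic on $|\re\lambda|<1/2$, and
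\[
|\gamma(\tfrac12+\lambda,\delta\times\tau)|\asymp C(\tau)^{-d(\delta)\re\lambda}.
\]
The implied constants are uniform in $\tau$, and in $\lambda$ on compact subsets of this strip.
\end{lemma}
\begin{proof}
Let $\phi$ be a tempered parameter of bounded dimension. We have
\[
\gamma(\tfrac12+\lambda,\phi)=\varepsilon(\tfrac12+\lambda,\phi)\,L(\tfrac12-\lambda,\phi^\vee)/L(\tfrac12+\lambda,\phi),
\]
and neither $L$-factor has a zero or a pole in the strip.

Let $F$ be non-archimedean, with residue field of order $q$. Each $L$-factor is a product of boundedly many terms $(1-\alpha q^{-s})^{-1}$ with $|\alpha|\leq1$. Also $|\varepsilon(\frac12+\lambda,\phi)|=C(\phi)^{-\re\lambda}$, where $C(\phi)=q^{a(\phi)}$ and $a(\phi)$ is the conductor exponent. So $|\gamma(\frac12+\lambda,\phi)|\asymp C(\phi)^{-\re\lambda}$. The number $a(\phi)$ differs from the sum of the ramification slopes of $\phi$ by at most $\dim\phi$. Tensoring with $\phi_\delta$ replaces each slope of $\phi_\tau$ which exceeds all slopes of $\phi_\delta$ by $d(\delta)$ copies of itself, and the other slopes remain bounded. Hence $C(\phi_\delta\otimes\phi_\tau)\asymp C(\phi_\tau)^{d(\delta)}$.

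Let $F$ be archimedean. Then $|\varepsilon|=1$ and $L(s,\phi)=\prod_i\Gamma_\R(s+\mu_i)$ with $\re\mu_i\geq0$, and the dual parameter has the complex conjugate $\mu_i$. Stirling's formula gives $|\gamma(\frac12+\lambda,\phi)|\asymp C(\phi)^{-\re\lambda}$ with $C(\phi)=\prod_i(1+|\mu_i|)$. The numbers $\mu_i$ of $\phi_\delta\otimes\phi_\tau$ lie within a bounded distance of those of $\phi_\tau$, each repeated $d(\delta)$ times. So again $C(\phi_\delta\otimes\phi_\tau)\asymp C(\phi_\tau)^{d(\delta)}$. In both cases we take $C(\tau)=C(\phi_\tau)$.
\end{proof}

\subsection*{A block version of the mirabolic subgroup}
For $1\leq m\leq n$, let $D_n^m\subset P_n$ consist of the matrices whose last $m$ rows are those of the identity. Thus $D^1_n=P_n$, the group $D_m^m$ is trivial, and $D_n^m=\GL(W)\ltimes W^m$ with $W=F^{n-m}$. We write its elements as $(g;x_1,\dots,x_m)$. We define three operations with values in $\cU(D_n^m)$.

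First, choose independent covectors $\eta_1,\dots,\eta_m$ on $W$. Their stabilizer in $\GL(W)$ is a copy of $D^m_{n-m}$. For a representation $\rho$ of this group, put
\[
J_m\rho=\Ind_{D^m_{n-m}\ltimes W^m}^{D^m_n}\Big(\rho\otimes\psi\big(\textstyle\sum_i\eta_i(x_i)\big)\Big).
\]
Then $J_1=I$. By Mackey theory, $J_m$ takes irreducible unitary representations to irreducible ones.

Second, for $m\geq2$ and $\rho\in\cU(D_{n-1}^{m-1})$, let $E'\rho$ be the extension of $\rho$ on which $x_m$ acts trivially.

Third, choose a non-zero covector $\xi$ on $W$, with kernel $W'$. The elements with $\xi\circ g=\xi$, with $x_1,\dots,x_{m-1}\in W'$ and with $x_m=0$ form a copy of $D^m_{n-1}$. Its $m$ columns are $x_1,\dots,x_{m-1}$ and the translation part $y\in W'$ of $g$. For $\rho\in\cU(D^m_{n-1})$, put
\[
T\rho=\Ind_{D^m_{n-1}\ltimes W}^{D^m_n}\big(\rho\otimes\psi(\xi(x_m))\big).
\]
For $n>m$, the group $D_n^m$ is transitive on the covectors on $F^{n-1}$ which do not vanish on $W$, and these form a conull set. Therefore
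\begin{equation}\label{eq-restriction}
(I\rho)|_{D_n^m}\cong T(\rho|_{D^m_{n-1}}),\qquad (E\sigma)|_{D_n^m}=E'(\sigma|_{D^{m-1}_{n-1}}).
\end{equation}

The following lemma is a Hilbert space form of the passage between the Zelevinsky and Shalika models of a Speh representation. Compare \cite{LM20} for non-archimedean $F$, and \cite{SS90} for $d=2$.

\begin{lemma}\label{lem-exchange} For $m\geq2$ and $d\geq1$, we have $T^{d-1}E'J_{m-1}^{d-1}1\cong J_m^{d-1}1$. In particular this representation of $D^m_{dm}$ is irreducible.
\end{lemma}
\begin{proof}
By induction on $d$, it suffices to prove the two identities
\[
TE'J_{m-1}\tau\cong J_mE'\tau,\qquad TJ_m\tau\cong J_mT\tau .
\]
Let $\eta=(\eta_1,\dots,\eta_{m-1})$ be independent covectors on $W'$, with common kernel $W''$ and stabilizer $S\subset\GL(W')$. Let $B=S\ltimes W'$, where $W'$ is the column $y$. Suppose that $\rho\in\cU(D^m_{n-1})$ is induced from $B\ltimes(W')^{m-1}$, with $B$ acting by some $\rho_0$ and the columns $x_1,\dots,x_{m-1}$ acting by $\psi(\sum\eta_i(x_i))$. Then $T\rho$ is induced from $B\ltimes((W')^{m-1}\times W)$.

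The group $B$ is transitive on the extensions of $\eta$ to $W$, since $y$ translates them by $(\eta_i(y))_i$, up to sign. The stabilizer of a suitable extension $\tilde\eta$ is $B_0=S\ltimes W''$. This is the stabilizer $D^m_{n-m}$ of $(\tilde\eta_1,\dots,\tilde\eta_{m-1},\xi)$ in $\GL(W)$. Lemma \ref{lem-Fourier} now gives
\[
T\rho\cong J_m(\rho_0|_{B_0}).
\]
If $\rho=E'J_{m-1}\tau$, then $\rho_0$ is the extension of $\tau\in\cU(S)$ on which $y$ acts trivially. So $\rho_0|_{B_0}=E'\tau$. If $\rho=J_m\tau$, then $\rho_0$ is induced from $\tau\otimes\psi(\xi'(y))$ on $S_{\xi'}\ltimes W'$, where $\xi'$ is a covector on $W'$ independent of $\eta$. Its restriction to $B_0$ is induced from $S_{\xi'}\ltimes W''$, and this is $T\tau$.
\end{proof}

\subsection*{The construction}

\begin{proposition}\label{prop-family} Put $R^0_z=1$. For each $m\geq1$ there is a holomorphic family $R_z^m$ for $G_{dm}$ such that:
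\begin{enumerate}
\item for imaginary $z$, $R^m_z$ is unitary and equivalent to $\pi^m_z$;
\item for every $z$, $R^m_z$ has depth $d$ and $AR^m_z\cong R^{m-1}_z$;
\item the restriction of $R^m_z$ to $D^m_{dm}$ is independent of $z$, and is equivalent to $J_m^{d-1}1$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $d=1$, then $\pi_z^m$ is a fixed unitary character and there is nothing to prove. Let $d\geq2$ and $n=dm$.

\emph{The case $m=1$.} For imaginary $z$, realize the tempered representation $\pi^1_z$ on $\cK_{n-1}$ by restricting Whittaker functions, and call the result $R_z$. Its restriction to $P_n$ is $I^{n-1}E1$, independently of $z$. The map $W|_{G_{n-1}}\mapsto\widetilde W|_{G_{n-1}}$ extends to an invertible operator
\[
U_z\colon\cK_{n-1}\to L^2(N_{n-1}\backslash G_{n-1},\psi^{-1}),
\]
since both sides carry an invariant inner product of the same irreducible representation. For $p\in P_n$, the operator $U_zR_z(\iota(p))U_z^{-1}$ is the standard action of $p$ on the target, which does not depend on $z$. By \eqref{eq-FE}, we have $U_z=U_0\Gamma_z$, where $\Gamma_z$ acts on the $\tau$-component in \eqref{eq-Plancherel} by the scalar
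\[
\Gamma_z(\tau)=\prod_{j=1}^k\frac{\gamma(\frac12+zs_j,\delta_j\times\tau^\vee)}{\gamma(\frac12,\delta_j\times\tau^\vee)}.
\]
Hence
\begin{equation}\label{eq-transpose}
R_z(\iota(p))=\Gamma_z^{-1}R_0(\iota(p))\Gamma_z\qquad(p\in P_n).
\end{equation}
The formula for $\Gamma_z(\tau)$ makes sense for all $z\in\Sigma$. By Lemma \ref{lem-gamma},
\[
|\Gamma_z(\tau)|\asymp C(\tau^\vee)^{-(\re z)\sum_jd_js_j}=1,
\]
uniformly in $\tau$ and locally uniformly in $z$. So $\Gamma_z^{\pm1}$ are bounded operators, holomorphic on $\Sigma$, and \eqref{eq-transpose} defines a holomorphic family for $\iota(P_n)$. The groups $P_n$ and $\iota(P_n)$ generate $G_n$ boundedly, by Gaussian elimination. Lemma \ref{lem-continuation}, with the constant family for $P_n$, gives $R^1_z$.

\emph{The case $m\geq2$.} Suppose that $R_z^{m-1}$ has been constructed. Consider the representations $R_z=I^{d-1}ER^{m-1}_z$ of $P_n$. As in \eqref{eq-restriction}, the group $D=D^m_n$ has a conull orbit in the homogeneous space from which they are induced. The stabilizer in $D$ of a suitable point of this orbit acts on the fiber through $D^{m-1}_{n-d}$ and a fixed unitary character. We take this point as the base point, and choose the Borel section with values in $D$. Then $R_z$ is a holomorphic family for $P_n$, unitary for imaginary $z$. By (3) for $m-1$, its restriction to $D$ does not depend on $z$. By \eqref{eq-restriction} and Lemma \ref{lem-exchange}, this restriction is the irreducible representation $J_m^{d-1}1$.

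Let $z$ be imaginary. By \eqref{eq-Speh} and Proposition \ref{prop-Sahi}, $\pi^m_z$ has depth $d$ and $A\pi_z^m\cong\pi_z^{m-1}$. So $R_z$ extends to a unitary representation of $G_n$ equivalent to $\pi^m_z$. The copy of $G_m$ in the lower right corner normalizes $D$. For $g$ in this copy, $R_z(g)R_0(g)^{-1}$ therefore commutes with the action of $D$, so it is a scalar. These scalars form a character of $G_m$, which is trivial on $\SL(m,F)$. Thus $R_z=R_0$ on $\SL(m,F)$. Since $m\geq2$, the groups $P_n$ and $\SL(m,F)$ generate $G_n$ boundedly. Lemma \ref{lem-continuation}, with the constant family for $\SL(m,F)$, gives $R_z^m$.
\end{proof}

\begin{theorem}\label{thm-existence} Every balanced product \eqref{eq-product} is irreducible, and is the module of a uniformly bounded representation $\pi$. This representation has a depth, and the module of $A\pi$ is the balanced product of the $u(\delta_j,m_j-1)\nu^{s_j}$.
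\end{theorem}
\begin{proof}
By Proposition \ref{prop-family}(2), Proposition \ref{prop-Mackey} and induction on $m$, every $R^m_z$ is irreducible. We identify its module. Let $e$ be the idempotent attached to a finite set of $K$-types. The idempotents $R^m_z(e)$ depend holomorphically on $z$, so their rank is constant, and it is finite for $z=0$. Thus $R^m_z$ is admissible. For $f=e*f*e\in C_c^\infty(G_{dm})$, the functions $\Tr R_z^m(f)$ and $\Tr\pi_z^m(f)$ are holomorphic and agree on the imaginary axis. So they agree on $\Sigma$. By linear independence of characters, $\pi_z^m$ is irreducible and isomorphic to $V(R_z^m)$.

Given a balanced product, group its factors according to the value $m$ of $m_j$. Take $z=1$ in the above for each group, and let $\pi$ be the product of the resulting representations. Proposition \ref{prop-Sahi} shows that $\pi$ has a depth and computes $A\pi$. By induction on $\max_jm_j$, the representation $A\pi$ is irreducible, and hence so is $\pi$. The order of the factors is then immaterial, because $\cR$ is commutative.
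\end{proof}

\section{Kirillov's conjecture for uniformly bounded representations}\label{sec-Kirillov}

\begin{lemma}\label{lem-finite} Let $\pi\in\cU(G_n)$ have finite length, and write $\pi|_{P_n}\cong\bigoplus_kI^{k-1}E\sigma_k$. Then each $\sigma_k$ has finite length.
\end{lemma}
\begin{proof}
View the $k$-th summand as a space of equivariant $\hill_{\sigma_k}$-valued functions on $P_n$. The component of a smooth vector of $\pi$ is a smooth function, and evaluation at the identity is a continuous map $\Lambda$ on the smooth vectors. This is clear if $F$ is non-archimedean. Otherwise it follows from the Sobolev embedding theorem on the group $P_n$. If a functional on $\hill_{\sigma_k}$ vanishes on the image of $\Lambda$, then by translation it vanishes on all values of all these functions, so it is zero. Hence $\Lambda(V(\pi))$ is dense in $\hill_{\sigma_k}$.

The map $\Lambda$ is $G_{n-k}$-equivariant up to a positive character. On $V(\pi)$ it factors through the Jacquet module for the Levi subgroup $G_{n-k}\times G_k$, and then through the $(N_k,\psi)$-coinvariants. For archimedean $F$, both are taken in the Lie algebra sense. The Jacquet module is admissible of finite length. Taking coinvariants is right exact, and the coinvariants of an irreducible module of $G_k$ are finite-dimensional (for archimedean $F$, because the module is finitely generated over the enveloping algebra of $N_k$); see \cite{BZ77} and \cite[Chapters 3 and 4]{Wal}. So $\Lambda(V(\pi))$ is an admissible module of finite length for $G_{n-k}$. Being dense, it equals $V(\sigma_k)$.
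\end{proof}

\begin{proposition}\label{prop-unique} Let $\pi,\pi'\in\cU(G_n)$ have finite length. Every module map $V(\pi)\to V(\pi')$ extends to a bounded intertwiner. In particular, $V(\pi)$ determines $\pi$ up to similarity.
\end{proposition}
\begin{proof}
We first show that an injective bounded intertwiner with dense range, between representations of finite length, is invertible. This is clear for $n=0$. For $n\geq1$, Proposition \ref{prop-Mackey} identifies the intertwiner with a tuple of intertwiners $\sigma_k\to\sigma_k'$. Each of these is injective with dense range. By Lemma \ref{lem-finite} and induction on $n$, each is invertible.

Now take the closure in $\pi\oplus\pi'$ of the graph of a module map. It is a subrepresentation whose module is the graph. Its projection to $\pi$ is injective with dense range, and so is invertible.
\end{proof}

\begin{theorem}\label{thm-Kirillov} Let $\pi\in\cU(G_n)$ be irreducible and admissible, with $n\geq1$. Then $\pi$ has a depth, and $A\pi$ is irreducible and admissible. In particular $\pi|_{P_n}$ is irreducible.
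\end{theorem}
\begin{proof}
\emph{Step 1: the commutant.} This step is Bernstein's argument \cite{Ber84}. Let $S$ be a bounded operator commuting with $\pi(P_n)$. The operators $\pi(f)$, $f\in C_c^\infty(G_n)$, are of trace class, and $f\mapsto\Tr(S\pi(f))$ is a distribution satisfying the hypotheses of Theorem \ref{thm-BB}. Hence
\[
\Tr\big((\pi(g)^{-1}S\pi(g)-S)\pi(f)\big)=0
\]
for all $g$ and $f$. By irreducibility, the $\pi(f)$ include all operators of rank one formed from $K$-finite vectors and covectors. So $S$ commutes with $\pi(G_n)$, and is a scalar.

By Proposition \ref{prop-Mackey}, we have $\pi|_{P_n}\cong I^{d-1}E\sigma$ for a single $d$, and every bounded endomorphism of $\sigma$ is a scalar. By Lemma \ref{lem-finite}, $\sigma$ has finite length. By Proposition \ref{prop-unique}, every endomorphism of $V(\sigma)$ is a scalar. In particular $\sigma$ has an infinitesimal character. It remains to show that $V(\sigma)$ is semisimple. This is clear if $n=1$, so let $n\geq2$.

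\emph{Step 2: the socle.} For a representation of finite length, let $\soc$ denote the closed span of its irreducible subrepresentations. Put
\[
M=I^{d-1}E(\soc\sigma).
\]
This is a non-zero closed $P_n$-invariant subspace of $\hill_\pi$. Induction in stages and \eqref{eq-Plancherel} give
\[
\pi|_{G_{n-1}}\cong\sigma\times\cK_{d-1}\cong\int^\oplus\sigma\times\tau\,d\mu(\tau).
\]
Each $\sigma\times\tau$ has an infinitesimal character, and only finitely many $\tau$ give the same one. Grouping the fibers accordingly, we obtain
\begin{equation}\label{eq-first}
\pi|_{G_{n-1}}\cong\int^\oplus H_\theta\,d\mu_1(\theta).
\end{equation}
Here $\theta$ runs over the characters of $\fz_{n-1}$, and $H_\theta$ is a finite direct sum of representations $\sigma\times\tau$ with infinitesimal character $\theta$. By Corollary \ref{cor-lattice}, $\soc(\sigma\times\tau)=(\soc\sigma)\times\tau$. So $M$ corresponds to $\int^\oplus\soc H_\theta\,d\mu_1(\theta)$.

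Apply the same construction to the irreducible representation $\pi\circ\iota$. The automorphism $\iota$ preserves $G_{n-1}$ and permutes its infinitesimal characters. We obtain a closed subspace $M'\subset\hill_\pi$ invariant under $\pi(\iota(P_n))$, and a second decomposition
\begin{equation}\label{eq-second}
\pi|_{G_{n-1}}\cong\int^\oplus H'_\theta\,d\mu_2(\theta).
\end{equation}
Again $H'_\theta$ has finite length and infinitesimal character $\theta$, and $M'$ corresponds to $\int^\oplus\soc H'_\theta\,d\mu_2(\theta)$.

\emph{Step 3: comparison.} Let $S$ be the bounded invertible intertwiner from the right side of \eqref{eq-first} to the right side of \eqref{eq-second} given by the identity of $\hill_\pi$. For $\zeta\in\fz_{n-1}$, let $Z_1,Z_2$ be the normal operators of multiplication by $\theta(\zeta)$ on the two direct integrals. The operators of $C_c^\infty(G_{n-1})$ commute with all multiplication operators. Using an approximate identity, we see that the span of the vectors $f\cdot v$, $f\in C_c^\infty(G_{n-1})$, is a core for $Z_1$. On these vectors,
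\[
SZ_1(f\cdot v)=S\big((\zeta*f)\cdot v\big)=(\zeta*f)\cdot Sv=Z_2S(f\cdot v).
\]
Thus $SZ_1\subset Z_2S$. By the Fuglede--Putnam theorem, $S$ intertwines the spectral projections of $Z_1$ and $Z_2$. Countably many $\zeta$ separate the infinitesimal characters, so $S$ intertwines multiplication by all bounded Borel functions of $\theta$.

It follows that $\mu_1$ and $\mu_2$ are equivalent, and that $S$ and $S^{-1}$ are decomposable. For almost every $\theta$, the fiber of $S$ is then a similarity $H_\theta\cong H'_\theta$, and it carries socle onto socle. Hence $M=M'$.

So $M$ is invariant under both $P_n$ and $\iota(P_n)$, which generate $G_n$. Therefore $M=\hill_\pi$ and $\sigma=\soc\sigma$. A semisimple module with only scalar endomorphisms is irreducible. The last assertion follows from Proposition \ref{prop-Mackey}.
\end{proof}

\begin{corollary}\label{cor-products} If $\pi_1\in\cU(G_{n_1})$ and $\pi_2\in\cU(G_{n_2})$ are irreducible and admissible, then so is $\pi_1\times\pi_2$.
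\end{corollary}
\begin{proof}
We use induction on $n_1+n_2$. The claim is trivial if some $n_i=0$. Otherwise $A\pi_1$ and $A\pi_2$ are irreducible and admissible by Theorem \ref{thm-Kirillov}, so $A\pi_1\times A\pi_2$ is irreducible. By Propositions \ref{prop-Sahi} and \ref{prop-Mackey}, $\pi_1\times\pi_2$ is irreducible already on the mirabolic subgroup.
\end{proof}

\section{A proof of the classification}\label{sec-classification}

\begin{theorem}\label{thm-main} An irreducible admissible module of $\GL(n,F)$ is uniformly bounded if and only if it is a balanced product. Every balanced product is irreducible, and it determines its factors up to order.
\end{theorem}
\begin{proof}
Balanced products are irreducible and uniformly bounded by Theorem \ref{thm-existence}. Their factors are unique by Theorem \ref{thm-Tadic}(1). Conversely, let $\pi\in\cU(G_n)$ be irreducible and admissible. We also write $\pi$ for its class in $\cR$.

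\emph{Step 1: $\pi$ is a product \eqref{eq-product} with all $|s_j|<1/2$.} The Hermitian dual $\pi^h(g)=\pi(g^{-1})^*$ is irreducible, admissible and uniformly bounded. If $\pi=L(a)$, then $\pi^h=L(a^h)$, where $a^h$ is obtained by replacing each $[\delta\nu^x]$ by $[\delta\nu^{-x}]$. So $a+a^h$ is a sum of terms $[\delta]$ and of terms $[\delta\nu^x]+[\delta\nu^{-x}]$ with $x>0$.

Let $a(\delta,m)$ be the Langlands datum of $u(\delta,m)$, and let $b(\delta,m,\alpha)$ be that of $u(\delta,m)\nu^\alpha\times u(\delta,m)\nu^{-\alpha}$. Both are zero for $m=0$. We have $[\delta]=a(\delta,1)$, and
\[
[\delta\nu^x]+[\delta\nu^{-x}]=
\begin{cases}
a(\delta,l+1)-a(\delta,l-1)&\text{if $x=l/2$, $l\geq1$},\\
b(\delta,l+1,\alpha)-b(\delta,l,\frac12-\alpha)&\text{if $x=l/2+\alpha$, $l\geq0$, $0<\alpha<\frac12$}.
\end{cases}
\]
By Theorem \ref{thm-Tadic}(2) and (3), there are therefore irreducible unitary representations $L(c)$ and $L(c')$ with $a+a^h+c=c'$. Then $L(c')$ is a constituent of $\pi\times\pi^h\times L(c)$. This product is irreducible by Corollary \ref{cor-products}, so
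\[
\pi\times\pi^h\times L(c)=L(c')\quad\text{in }\cR.
\]
The right side is a product of primes $u(\delta,m)\nu^s$ with $|s|<1/2$. Since $\cR$ has unique factorization and its units are $\pm1$, the class $\pi$ is, up to sign, a product of some of these primes. The sign is positive because both are classes of modules.

\emph{Step 2: the product is balanced.} We use induction on $n$. Write $\pi$ as in \eqref{eq-product}. Let $\beta$ be the product of the $u(\delta_j,m_j-1)\nu^{s_j}$, and let $\beta'$ be the product of the $u(\delta_j,m_j-1)\nu^{-s_j}$. For $t\in\R$, the product $\pi\times\nu^{it}\pi^h$ is balanced, since its exponents cancel in pairs. By Proposition \ref{prop-unique}, its adduced representation is the one computed in Theorem \ref{thm-existence}. Comparing this with Proposition \ref{prop-Sahi} gives
\[
A\pi\times\nu^{it}A(\pi^h)=\beta\times\nu^{it}\beta'\quad\text{in }\cR.
\]
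For all but countably many $t$, no prime factor of $A\pi$ divides $\nu^{it}\beta'$, and no prime factor of $\beta$ divides $\nu^{it}A(\pi^h)$. Hence $A\pi=\beta$.

The representation $A\pi$ is irreducible, admissible and uniformly bounded. By the induction hypothesis and the uniqueness of the factors, $\beta$ is balanced. This gives the equations in \eqref{eq-balanced} for $m\geq2$. Finally, the central character of $\pi$ is bounded, so $\sum_jm_jd(\delta_j)s_j=0$. This gives the equation for $m=1$.
\end{proof}

\begin{corollary}\label{cor-SL} An irreducible admissible module of $\SL(n,F)$ is uniformly bounded if and only if it occurs in the restriction of a balanced product.
\end{corollary}
\begin{proof}
The constituents of such a restriction are subrepresentations of a uniformly bounded representation. Conversely, let $\pi_0$ be an irreducible admissible uniformly bounded representation of $\SL(n,F)$. Extend it by a unitary character to the product of $\SL(n,F)$ with the center of $G_n$, which is a normal subgroup of finite index. Induce to $G_n$, and take an irreducible subrepresentation. This is uniformly bounded and admissible, and its restriction contains $\pi_0$.
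\end{proof}

An irreducible generic module is a product of twisted discrete series. So unique factorization gives the following.

\begin{corollary}\label{cor-generic} An irreducible generic module $\delta_1\nu^{s_1}\times\cdots\times\delta_k\nu^{s_k}$ is uniformly bounded if and only if its central character is unitary and $|s_j|<1/2$ for every $j$. \qed
\end{corollary}

\begin{corollary}\label{cor-unitary} Let $\pi\in\cU(G_n)$ be irreducible and admissible. Suppose that $V(\pi)$ is Hermitian, or that it has the infinitesimal character of the trivial representation. Then $\pi$ is similar to a unitary representation.
\end{corollary}
\begin{proof}
Write $V(\pi)$ as a balanced product. In the first case, the list of factors is invariant under $s_j\mapsto-s_j$. In the second case, the real parts of the exponents in the infinitesimal character lie in $\frac12\Z$. Those coming from the $j$-th factor lie in $s_j+\frac12\Z$, so every $s_j$ is zero. In both cases $V(\pi)$ is unitarizable by Theorem \ref{thm-Tadic}(3), and Proposition \ref{prop-unique} applies.
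\end{proof}

\begin{remark}
For $n\geq3$, the rank-one criterion in terms of matrix coefficients fails arbitrarily close to the unitary dual. Consider the degenerate principal series $u(1,n-1)\nu^s\times\nu^{-(n-1)s}$ on projective space, where $1$ is the trivial character of $F^\times$. For generic small real $s\neq0$, it is irreducible and its matrix coefficients vanish at infinity modulo the center. It is not balanced, so it is not uniformly bounded.
\end{remark}

\end{document}
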